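# Logarithmic coarsening and its arrest for random initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The logarithmic law of one-dimensional coarsening is usually inferred from the interaction of two domain walls. We prove it for the Allen–Cahn equation itself, on the infinite line, starting from a random perturbation of the unstable phase. At all large times, the density of walls lies between two constant multiples of $1/\ln t$. A periodic inhomogeneity of small amplitude $\epsilon$ stops the process at a density of order $1/\ln(1/\epsilon)$. For the homogeneous equation, the upper bound holds in any dimension.

## 1. Introduction

A system quenched into an unstable state breaks up into domains of stable phases, which then grow (*coarsening*). As the basic example, let us take the *Allen–Cahn equation*
$$\phi_t=\phi_{xx}+f(\phi),\qquad f(\phi)=2\phi(1-\phi^2).\tag{1}$$
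It is the equation $\phi_t=\phi_{xx}+\phi-\phi^3$ with length measured in units of $\sqrt2$ and time in units of $2$. Its domain walls $\pm\tanh(x-x_0)$ attract each other, and a domain of length $l$ lives for a time of order $e^{2l}$ [1, 2]. From this, Nepomnyashchy's review [1] infers that the density of walls is at most about $2/\ln t$. It also argues that inhomogeneities stop the process once pinning outweighs attraction.

Such laws cannot hold for all initial data. A stationary periodic pattern never coarsens, while a front can erase the same pattern at a finite speed [3]. A proof for the infinite system must use the disorder to exclude both scenarios at every stage.

The slow motion of finitely many walls is rigorously understood [4–7], and so is their pinning [8]. Eckmann and Rougemont [9] treated prepared configurations of distant walls on the line. Wall statistics are known for a reduced model in which the shortest of independent domains is repeatedly removed [10–12]. The Kohn–Otto method [13] gives one-sided, time-averaged power laws, and the theory of extended dissipative systems [14] gives convergence on average to the set of all equilibria, including unstable ones. For random data, Hairer, Lê and Rosati [15] described the formation of fronts and their motion by curvature. To our knowledge, neither side of the logarithmic law has been proved for (1) with a disordered initial state.

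Let us take
$$\phi(x,0)=\tanh u_0(x),\qquad u_0(i)=\xi_i\quad(i\in\mathbb Z),\tag{2}$$
with $u_0$ linear between integers. The $\xi_i$ are independent, with a common even probability density of bounded variation supported in $[-\frac12,\frac12]$. Uniform noise of arbitrarily small amplitude is an example.

As in [13], we count walls by their energy. One wall has energy $8/3$, so we define the *density of walls* as
$$\rho(t)=\tfrac38\langle\mathcal E\rangle,\qquad \mathcal E=\phi_x^2+(1-\phi^2)^2.\tag{3}$$
Here $\langle\cdot\rangle$ is the expectation averaged over $x$. By the ergodic theorem, it almost surely equals the spatial mean in a single realization.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all sufficiently large $t$,*
$$\frac{c}{\ln t}\le\rho(t)\le\frac{2}{\ln t-9\ln\ln t},\tag{4}$$
*and for all $x>0$,*
$$\mathbb P\{\phi(\cdot,t)\text{ does not change sign on }[0,x]\}\le3e^{-cx/\ln t}.\tag{5}$$

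Next, consider the inhomogeneous model discussed in [1],
$$\phi_t=\phi_{xx}+f(\phi)+\epsilon F(x)\phi,\tag{6}$$
where $F$ is smooth, non-constant, and has an integer period. Define $\rho_\epsilon$ by (2) and (3).

**Theorem 2.** *There are $c,C,t_*>0$ such that, for all small $\epsilon>0$ and all $t\ge t_*$,*
$$\frac{c}{\ln\min(t,1/\epsilon)}\le\rho_\epsilon(t)\le\frac{C}{\ln\min(t,1/\epsilon)}.\tag{7}$$

Section 2 proves the upper bound in (4), and Section 3 proves the remaining statements. No equations of motion for the walls are used.

## 2. Coarsening in one dimension: elimination of short domains

### 2.1. Comparison properties

Put $\phi=\tanh u$ and $b=1-\phi^2$. Then
$$u_t=u_{xx}+2\tanh u\,(1-u_x^2).\tag{8}$$
We refer to $u(\cdot,0)$ as the *data*, and consider only solutions of (1) with 1-Lipschitz data. Three facts will be used throughout.

1. *The gradient bound* (cf. [16, 17]). We have $|u_x|\le1$ at all times. To see this, solve (8) with $1-u_x^2$ replaced by its positive part. Then $u_x$ obeys the heat equation wherever $|u_x|>1$, and the maximum principle applies. Interior parabolic estimates bound all derivatives of $u$ uniformly for $t\ge1$.

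2. *Shifts.* Let $\mathcal N\Psi=\Psi_t-\Psi_{xx}-f(\Psi)$. For $\Psi=\tanh(u-k(t))$ with $k\ge0$,
$$\mathcal N\Psi=(1-\Psi^2)\left[-\dot k+2(\phi-\Psi)(1-u_x^2)\right]\ge-\dot k\,(1-\Psi^2).\tag{9}$$
In particular, raising the data by a constant $h>0$ raises $u$ by at least $h$.

3. *Positive correlations.* The solution of (1), (2) increases with each $\xi_i$. By Harris's inequality [18], two increasing events are positively correlated, while an increasing and a decreasing event are negatively correlated. The law of $\phi$ is invariant under $\phi\to-\phi$ and integer translations.

### 2.2. Response to a uniform shift

A solution that lingers near an unstable pattern is very sensitive to its data. On the other hand, a bounded monotone function of random data cannot be very sensitive on average. Related response estimates appear in [19–21], and the computation below is a parabolic relative of the Sternberg–Zumbrun inequality [22].

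Let $v_i=\partial\phi/\partial\xi_i\ge0$ and $v=\sum_iv_i$. Then
$$v_t=v_{xx}+f'(\phi)v,\qquad v(\cdot,0)=b(\cdot,0).$$
Integrating over $\xi_i$ shows that $\mathbb Ev_i$ is at most twice the supremum of the density. Since $f'\le2$, comparison with the heat kernel bounds the sum over $|i-x|>4t+1$ by $2e^{2t-4t}$. Hence
$$\mathbb Ev(x,t)\le Ct,\qquad t\ge1.\tag{10}$$

The derivative $\phi_x$ solves the same equation as $v$, whereas
$$b_t-b_{xx}-f'b=-2b^2(1-u_x^2).$$
Therefore $b\le v\le e^{2t}b$. For $\omega=\sqrt{\mathcal E}=(\phi_x^2+b^2)^{1/2}$, these two equations give
$$\omega(\omega_t-\omega_{xx}-f'\omega)=-Q,\qquad Q=2b^3(1-u_x^2)+\frac{b^2u_{xx}^2}{1+u_x^2}.\tag{11}$$
The quantity $Q\ge0$ measures the deviation from an isolated wall, for which $u_x=\pm1$.

Set $g=\ln(\sqrt2\,v/\omega)\ge0$. Then
$$\mathcal Eg_t=(\mathcal Eg_x)_x+\mathcal Eg_x^2+Q,\qquad \mathcal E_t=2(\phi_x\phi_t)_x-2\phi_t^2.$$
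All terms are uniformly bounded on compact time intervals in $[1,\infty)$, so $x$-derivatives have zero mean. Thus $\rho$ is non-increasing, $\int_1^\infty\langle\phi_t^2\rangle dt\le1$, and
$$\frac{d}{dt}\langle\mathcal Eg\rangle=\langle Q+\mathcal Eg_x^2-2\phi_x\phi_tg_x-2g\phi_t^2\rangle\ge\langle Q\rangle-\langle(1+2g)\phi_t^2\rangle.\tag{12}$$

Let us integrate (12) over $[1,T]$. We use $g\le2\ln T+2v/(bT^2)$, together with $\mathcal E\le2b$, $\phi_t^2\le Cb$ and (10). The result is
$$\int_1^T\langle Q\rangle\,dt\le C\ln T,\qquad T\ge2.\tag{13}$$
Consequently, for every large $t$ we can fix a deterministic time $s=s(t)\in[t/4,t/2]$ with
$$\langle Q\rangle(s)\le C\,t^{-1}\ln t.\tag{14}$$

### 2.3. Density of domain walls

Take $a=\frac14\ln t-2\ln\ln t$. Let $c_a\le2/(3a)$ be the mean of $\operatorname{sech}^4$ over $[-a,a]$. Define $\Phi(z)=\int_{-a}^z(\operatorname{sech}^4z'-c_a)\,dz'$ for $|z|\le a$, and $\Phi=0$ elsewhere.

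The function $\Phi$ is Lipschitz and uniformly bounded, and $b\ge e^{-2a}$ where $|u|\le a$. At time $s$, the identity $\langle(\Phi(u)u_x)_x\rangle=0$ therefore gives
$$\langle b^2u_x^2\rangle\le c_a+16e^{-4a}+Ce^{2a}\langle Q\rangle^{1/2}\le\frac2{3a}+O(\ln^{-3}t).$$
Also, $\mathcal E=2b^2u_x^2+b^2(1-u_x^2)\le2b^2u_x^2+Q^{1/2}$. Hence
$$\rho(t)\le\rho(s)\le\frac1{2a}+O(\ln^{-3}t),$$
which implies the upper bound in (4).

### 2.4. Minimum domain length

Let $N$ be a large multiple of $10$, to be chosen in Section 3.4. Set
$$\gamma=\frac1{4N^4},\qquad \kappa=\frac{2+\gamma}{1+\gamma}\in(1,2),\qquad\delta=\frac{4-\kappa^2}{12},$$
and fix $C_0\ge1$ with $1-\tanh C_0\le\delta/6$. Let $r=r(t)$ be the largest multiple of $N$ not exceeding $\frac{1-\gamma}2\ln t$.

**Lemma 1.** *Let $W$ be a given interval of length $O(\ln t)$. With probability $1-o(1)$, the profile $u(\cdot,s)$ is regular on $W$, in the following sense. Its zeros in $W$ are simple and more than $r$ apart, and each point of $W$ with $|u|\le C_0$ lies within $2C_0$ of a zero.*

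*Proof.* Enlarge $W$ by $\ln t$ on both sides. By (14) and Markov's inequality, $\int Q\,dx\le t^{-1+\gamma/4}$ over the enlarged interval with probability $1-o(1)$.

Put $a=\frac{1-\gamma/2}4\ln t$. Where $|u|\le a$ we have $b^2\ge t^{-1+\gamma/2}$, so the integral of $u_{xx}^2$ over that set is at most $2t^{-\gamma/4}$. Thus $u_x$ varies by $o(1)$ on each component of the set.

If a component contains a point of $W$ with $|u|\le C_0$, the first term of $Q$ forces $|u_x|=1-o(1)$ near that point, and hence on the whole component. There $u$ runs monotonically between $-a$ and $a$. Since $2a>r$, both claims follow. ∎

## 3. Factors limiting coarsening

For the lower bound, we show that the sign of $\phi(0,t)$ is essentially decided by the data within a distance $O(\ln t)$. Domains that are too long to collapse block the influence of distant data. Only a nearly periodic pattern has no such domains, and we shall see that these patterns are rare unless very long domains are frequent.

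### 3.1. Long domains as barriers

We use supersolutions of the Fife–McLeod type [23]. Suppose that $|\Psi|\le1$ and $\mathcal N\Psi\ge\eta(t)(1-\Psi^2)$ with $\eta\ge0$. Let $\beta$ satisfy
$$0\le\beta\le\delta/2,\qquad 6\beta\le\delta\eta\ \text{ wherever }\ 1-\Psi^2\ge\delta.\tag{15}$$
Then
$$\mathcal N(\Psi+\beta)\ge\beta_t-\beta_{xx}+\kappa^2\beta.\tag{16}$$
Indeed, $f'(z)=-4+6(1-z^2)$. For $z\in[\Psi,\Psi+\beta]$, the sum $\kappa^2+f'(z)$ is non-positive if $1-\Psi^2<\delta$, and it is at most $6$ otherwise.

**Lemma 2.** *Let $a$ be large and $0\le\theta\le\delta/6$. If $\phi(x,t_0)\le\tanh(|x-y|-a)+\theta$ for all $x$, then*
$$1+\phi(y,t_0+\tau)\le6e^{4-2a}+\theta e^{-\tau},\qquad0\le\tau\le e^{2\kappa a}.\tag{17}$$

*Proof.* Take
$$\Psi=\tanh(|x-y|-\alpha(\tau)),\qquad\beta=\theta e^{-\tau}+4e^{4-2a}e^{-\kappa|x-y|},$$
$$\alpha(0)=a,\qquad-\dot\alpha=\eta=\frac6\delta\left(\theta e^{-\tau}+Ce^{-(2+\kappa)a}\right).$$
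In the stated time range, $\alpha\ge a-2$. Where $1-\Psi^2\ge\delta$ we have $|x-y|\ge a-O(1)$, so (15) holds for a suitable $C$. By (16), $\Psi+\beta$ is a supersolution for $x\ne y$. Its corner at $y$ is concave, because $\operatorname{sech}^2\alpha<4\kappa e^{4-2a}$. Hence $\phi\le\Psi+\beta$, which gives (17). ∎

The lemma and its mirror image under $\phi\to-\phi$ have two consequences. First, take $\theta=0$ and use the gradient bound: if $|u(y,t_0)|\ge a$, then $|u(y,\cdot)|\ge a-3$ for a time $e^{2\kappa a}$.

Secondly, suppose that a regular profile at time $s(t)$ has a zero-free interval with midpoint $y$ and length $l$, where $(1+4\gamma)r\le l=O(\ln t)$. Take $\theta=\delta/6$ and $a=l/2-3C_0$. Then $u(y,t)$ has the sign of that interval, and
$$|u(y,t)|\ge l/2-C\ge\tfrac14(1+\gamma)^2\ln t.\tag{18}$$

Let us call $y$ a *barrier* for the time interval $[t_1,t_2]$ if $|u(y,t_1)|\ge\frac{1+\gamma}4\ln t_2$. Thus (18) provides a barrier for $[t,t^{1+\gamma}]$.

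**Lemma 3.** *Let $\phi$ and $\bar\phi=\tanh\bar u$ be solutions. Let the ends of $I=[y_1,y_2]$ be barriers of $\bar\phi$ for $[t_1,t_2]$, with $t_2$ large. Let $k(t)\in[0,1]$ decrease at a constant rate $\eta\ge t_2^{-1-\gamma/2}$, and let $0\le\sigma\le t_2^{-2}$. If $\phi\le\tanh(\bar u-k)+\sigma$ on $I$ at time $t_1$, then*
$$\phi\le\tanh(\bar u-k)+\sigma+e^{-\operatorname{dist}(x,\partial I)}\quad\text{on }I\times[t_1,t_2].\tag{19}$$

*Proof.* Put $a=\frac{1+\gamma}4\ln t_2$, so that $e^{2\kappa a}=t_2^{1+\gamma/2}$. Take
$$\Psi=\tanh(\bar u-k),\qquad \beta=\sigma+e^{9-2a}\left(e^{-\kappa(x-y_1)}+e^{-\kappa(y_2-x)}\right).$$
We have $|\bar u(y_i,t)|\ge a-3$ throughout, so points with $1-\Psi^2\ge\delta$ are at least $a-O(1)$ away from both ends. At such points $\beta\le\sigma+Ce^{-(2+\kappa)a}=o(\eta)$. By (9) and (16), $\Psi+\beta$ is a supersolution.

It remains to check the ends. At a positive barrier, $\Psi\ge\tanh(a-4)$, so $\Psi+\beta\ge1$. At a negative barrier, the hypothesis gives $u(y_i,t_1)\le-a+1$. Lemma 2 then yields $\phi(y_i,t)\le-1+6e^{6-2a}\le\Psi+\beta$. The comparison principle gives (19). ∎

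### 3.2. Nearly periodic patterns

In this subsection we work at time $s(t)$ and measure length in units of $r$. Translations by multiples of $\nu=1/N$ preserve the law. Define
$$p_t(m)=\mathbb P\{u>0\text{ on }(0,m)\}.$$
A regular profile has the following *filling property*: if $u\ge0$ on a set whose gaps have length at most $1$, then $u>0$ in the interior of its convex hull. Applying Harris's inequality at the points $0,1,\dots,m$, we get, for fixed $m$,
$$p_t(m)\ge2^{-m-1}-o(1).\tag{20}$$

Let $\Pi_t$ be the event that $[0,N^4]$ contains no zero-free interval of length $1+4\gamma$. Put $m_1=N^3$ and $m_2=N^4/10$.

**Lemma 4.** *As $t\to\infty$,*
$$\mathbb P(\Pi_t)\le6N\,p_t(m_1)^2+1536\,N^{-1}p_t(m_2)+o(1).\tag{21}$$

*Proof.* Irregular profiles contribute $o(1)$ to each probability below. Define
$$U=\bigcup_{i=0}^{m_2}\left[2i+\nu+4(2i+1)\gamma,\ 2i+1\right],\qquad G_y=\{u\ge0\text{ on }y+U\},$$
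and $q=\mathbb P(G_0)$. Each interval of $U$ has length at least $3/4$.

On $\Pi_t$, consecutive zeros are between $1$ and $1+4\gamma$ apart. There is an upward crossing in $[y,y+\nu]$ for one of the $3N$ values $y\in\nu\mathbb Z\cap[0,3)$. Then $u\ge0$ on $y+U$ and $u\le0$ on $y+1+U$. The first event is increasing and the second is decreasing, so
$$\mathbb P(\Pi_t)\le3Nq^2+o(1).$$

To estimate $q$, consider the events $G_y$ with $y\in4\nu\mathbb Z\cap[0,\frac14]$. There are at least $N/16$ of them. The first $m_1$ gaps of $U$ have length at most $1+4\nu$. Hence, if two of these events occur, the filling property gives $u>0$ on $(1,m_1+1)$. Outside that event they are disjoint, so
$$\mathbb P\Big(\bigcup_yG_y\Big)\ge\frac N{16}\big(q-p_t(m_1)\big)-o(1).$$

Each of these $G_y$ also implies that $u\ge0$ on all intervals $[2i+\frac12,2i+1]$ with $0\le i\le m_2$. This increasing event and its translate by $1$ together force $u>0$ on $(1,m_2+1)$. By Harris's inequality,
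$$\mathbb P\Big(\bigcup_yG_y\Big)^2\le p_t(m_2)+o(1).$$
Thus $q\le p_t(m_1)+16N^{-1}p_t(m_2)^{1/2}+o(1)$, and (21) follows. ∎

Let us call a time $t$ *rich* if $p_t(M)>M^{-0.9}$ for $M=m_1$ or $M=m_2$. At large times that are not rich,
$$\mathbb P(\Pi_t)\le C_1N^{-4.4},\tag{22}$$
where $C_1$ is an absolute constant. It is essential that the exponent exceeds $4$, because we shall sum (22) over $O(N^4)$ times.

### 3.3. The screening length

We return to the original unit of length. Fix a large final time $t_{\rm f}$ and put $\Lambda=\ln t_{\rm f}$. In Sections 3.3 and 3.4:

- the time parameters $T$ and $t_j$ are at least $\Lambda^{1/40}$;
- lengths are at most $\Lambda^2$ and are rounded up to integers;
- shifts satisfy $\Lambda^{-5}\le h\le\Lambda^{-3}$.

Since the density of $\xi_i$ has bounded variation, shifting $O(\Lambda^2)$ variables by $O(h)$ changes their joint law by $o(1)$ in total variation.

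Write $\phi[\xi]$ for the solution of (1), (2). For an interval $I$, let $\phi_I^\pm[\xi]=\tanh u_I^\pm[\xi]$ be the solutions whose data are the largest and smallest 1-Lipschitz extensions of $u_0|_I$. They depend only on the variables in $I$, and they enclose every solution with the same data on $I$.

We say that $L$ *screens* $(T,h)$ if, for $I=[-L,L]$, with probability at least $1/2$,
$$\phi_I^+[\xi-h](0,t)\le\phi_I^-[\xi+h](0,t)+(h/T)^2\quad\text{for all }t\le T.\tag{23}$$
This property is preserved when $L$ or $h$ increases, or $T$ decreases.

**Lemma 5.** *Let $L$ screen $(T,h)$, and let $I=[-Y,Y]$ with $Y=X+n(2L+1)$. With probability at least $1-2^{1-n}-o(1)$, any solutions $\phi$ and $\bar\phi$ with respective data $\xi-3h$ and $\xi$ on $I$ satisfy*
$$\phi\le\tanh(\bar u-h/2)+e^{-(X-|x|)},\qquad|x|\le X,\quad t\le T.\tag{24}$$

*Proof.* Place $n$ disjoint blocks of $2L+1$ sites on each side of $[-X,X]$. With the stated probability, each side has a block in which the translate of (23) holds with $\xi-h$ in place of $\xi$. Let $y_1,y_2$ be the centers of two such blocks.

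Raising the data of $\phi$ by $h$ raises $u$ by at least $h$. Therefore $\tanh(u+h)\le\bar\phi+(h/T)^2$ at $y_1,y_2$. The map $\tanh z\mapsto\tanh(z-h)$ is 2-Lipschitz, so $\phi\le\tanh(\bar u-h)+2(h/T)^2$ there.

Let $k$ decrease linearly from $h$ to $h/2$ on $[0,T]$. Take
$$\Psi=\tanh(\bar u-k),\qquad\beta=2(h/T)^2\left(e^{-\kappa(x-y_1)}+e^{-\kappa(y_2-x)}\right).$$
Condition (15) holds with $\eta=h/(2T)$. Comparison on $[y_1,y_2]$ gives (24). ∎

The next two lemmas extend screening to later times.

**Lemma 6.** *Let $L$ screen $(T,h)$. Let $T=t_0<\dots<t_J=T'$, with $J$ bounded and $t_1\ge\Lambda^{12/\gamma}$. Suppose that, with probability at least $3/4$, $\phi[\xi]$ has barriers $y_j^\pm$ for each $[t_j,t_{j+1}]$, and that consecutive points of*
$$-X<y_0^-<\dots<y_{J-1}^-<0<y_{J-1}^+<\dots<y_0^+<X$$
*are at least $D=4\ln T'$ apart. Then $X+5(2L+1)$ screens $(T',3h)$.*

*Proof.* Apply Lemma 5 with $n=5$, $\phi=\phi_I^+[\xi-3h]$ and $\bar\phi=\phi[\xi]$. Then apply Lemma 3 successively on the intervals $[y_j^-,y_j^+]$, with $\sigma=(j+1)e^{-D}$. At each step let $k$ decrease by $h/(2J)$. The condition on $\eta$ holds because $t_{j+1}^{\gamma/2}\ge\Lambda^6$. We obtain
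$$\phi_I^+[\xi-3h](0,t)\le\phi[\xi](0,t)+(J+1)e^{-D},\qquad t\le T'.$$
The mirror argument bounds $\phi_I^-[\xi+3h]$ from below, using the same barriers. Finally, $2(J+1)e^{-D}\le(3h/T')^2$, and the probability of failure is at most $\frac14+\frac2{16}+o(1)<\frac12$. ∎

**Lemma 7.** *Fix an integer $M\ge4$ and $p>0$. Suppose that $p_T(M)\ge p$ and that $L\ge4M\ln T$ screens $(T,h)$. Put $n=\lceil\log_2(8/p)\rceil$ and $I=[-4nL,4nL]$. Then*
$$\mathbb P\left\{u_I^-[\xi](0,T)\ge\tfrac15M\ln T\right\}\ge p/2.\tag{25}$$
*If also $T^{M/2}\ge\Lambda^{12/\gamma}$, then $C_2\,p^{-1}\ln(2/p)\,L$ screens $(T^{M/2},3h)$, where $C_2$ is an absolute constant.*

*Proof.* Put $a=\frac15M\ln T+1$. By (18) with $l=Mr$, we have $u[\xi](0,T)\ge a$ with probability at least $p-o(1)$. The same holds for $u_I^+[\xi]$ by comparison, and for $u_I^+[\xi-3h]$ by closeness of the laws.

Now apply Lemma 5 with $X=L\ge2a$. With probability at least $3p/4-o(1)$, it gives $1-\phi_I^-[\xi](0,T)\le3e^{-2a}$. This proves (25).

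The event in (25) makes the center of $I$ a barrier of $\phi[\xi]$ for $[T,T^{M/2}]$. Place $\lceil6/p\rceil$ disjoint translates of $I$ on each side of the origin. By independence, both sides contain a barrier with probability at least $1-2e^{-3}>3/4$. Lemma 6 applies with $J=1$. ∎

### 3.4. Renormalization and the logarithmic law

Let us show that the screening length can be made to grow more slowly than $\ln T$, as long as it is large compared with $\ln T$.

**Lemma 8.** *There are absolute constants $N$ and $\lambda_0$ with the following property. If $T\ge\Lambda^{12/\gamma}$ and $L\ge\lambda_0\ln T$ screens $(T,h)$, then $K^{0.95}L$ screens $(T^K,9h)$ for some $K\in[16,N^4]$.*

*Proof.* Put $t_j=T^{(1+\gamma)^j}$. Let $J$ be the first index at which either $t_J$ is rich or $(1+\gamma)^J\ge16$. Then $J\le12N^4$ and $t_J\le T^{17}$.

For each $j<J$, place a window of length $N^4r(t_j)$, with integer ends, on each side of the origin. Order and separate the windows as required in Lemma 6. They fit into $[-X,X]$ with $X\le C(N)\ln T$, and $X\le L$ if $\lambda_0$ is large.

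By Lemma 1, (18) and (22), all the windows contain their barriers, except with probability $24C_1N^{-0.4}+o(1)$. This is less than $1/4$ for large $N$. Lemma 6 then shows that $12L$ screens $(t_J,3h)$. For $J=0$ this conclusion is trivial.

If $(1+\gamma)^J\ge16$, take $K=(1+\gamma)^J$ and note that $12<16^{0.95}$.

Otherwise $t_J$ is rich. Apply Lemma 7 at that time, with the corresponding $M\in\{m_1,m_2\}$ and $p=M^{-0.9}$. The condition $12L\ge4M\ln t_J$ holds for large $\lambda_0$. We reach the time $T^K$ with $K=(1+\gamma)^JM/2$, and the screening length is at most
$$12C_2M^{0.9}\ln(2M)\,L\le(M/2)^{0.95}L$$
for large $N$. We fix $N$ first and then $\lambda_0$. ∎

To start the iteration, take $T=\Lambda^{1/40}$, $h=\Lambda^{-5}$ and $L=5T$. Since $f'\le2$, two solutions with equal data on $[-L,L]$ differ at the origin by at most $4e^{2T-25T/4}$ for $t\le T$. Thus $L$ screens $(T,h)$.

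Next apply Lemma 7 with $M=960/\gamma$ and $p=2^{-M-2}$, as permitted by (20). It shows that $C\Lambda^{1/40}$ screens $(\Lambda^{12/\gamma},3\Lambda^{-5})$.

Now iterate Lemma 8 until $\ln T\ge\Lambda$. Each round multiplies $\ln T$ by $K$ and replaces the ratio $\lambda=L/\ln T$ by $\max(\lambda_0,K^{-1/20}\lambda)$. All lengths are $O(\Lambda^{1+1/40})$. There are at most $1+\log_{16}\Lambda$ rounds, so $h\le27\Lambda^{-4}$. The restrictions of Section 3.3 are therefore respected. The $o(1)$ errors do not accumulate, because each round restores the probability $1/2$ in (23).

Initially $\lambda\le C\Lambda^{1/40}$, and the product of the factors $K$ is at least $c\Lambda/\ln\Lambda$. Hence $\lambda=\lambda_0$ at the end, and
$$L=\lambda_0N^4\ln t_{\rm f}\quad\text{screens}\quad(t_{\rm f},\Lambda^{-3}).\tag{26}$$

Finally, use Lemma 5 with $h=\Lambda^{-3}$, $n=4$ and $X=L$. By symmetry and closeness of the laws, $\phi_I^+[\xi-3h](0,t_{\rm f})\ge0$ with probability at least $\frac12-o(1)$. Since $e^{-L}\ll h$, inequality (24) gives
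$$\mathbb P\{\phi_I^-[\xi](0,t_{\rm f})>0\}\ge\tfrac12-\tfrac18-o(1)\ge\tfrac13.$$

Thus the data in a block of length $O(\ln t_{\rm f})$ force a positive value at its center with probability at least $1/3$. The same is true for a negative value. Disjoint blocks are independent, so $k$ of them contain no sign change with probability at most $2(2/3)^k$. This proves (5).

Near a zero $y$, the gradient bound gives $\mathcal E\ge\operatorname{sech}^4(x-y)$. Two adjacent blocks therefore have mean energy bounded below by an absolute constant. This gives the lower bound in (4) and completes the proof of Theorem 1.

### 3.5. Arrest by a periodic inhomogeneity

Let $\phi^\epsilon$ solve (6), (2). We first show that it follows the homogeneous solution for a long time. Use (16) with
$$\beta=2\epsilon\max|F|,\qquad \eta=6\beta/\delta,\qquad \Psi=\tanh(u[\xi+h]-h+\eta t).$$
Then $\Psi+\beta$ is a supersolution of (6) for $t\le h/\eta$. Together with the mirror argument, this gives, at any time $t$,
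$$\phi[\xi-h]-C\epsilon\le\phi^\epsilon\le\phi[\xi+h]+C\epsilon,\qquad h=C\epsilon t.\tag{27}$$

Estimate (10) also holds for shifted data, so $\langle|\phi^\epsilon-\phi|\rangle\le C\epsilon t^2$ for $t\ge1$. Second derivatives are bounded, and integration by parts yields $|\rho_\epsilon-\rho|\le C\epsilon t^2$. Hence (7) holds up to $t_\epsilon=\epsilon^{-1/3}$. The upper bound persists afterwards, because $\langle\mathcal E-\epsilon F\phi^2\rangle$ is non-increasing for (6).

For the lower bound, apply (25) at $T=t_{\rm f}=t_\epsilon$ with $M=20$, using (20) and (26). The shift $h=C\epsilon^{2/3}$ in (27) changes the law of a block by $o(1)$. Thus, with probability bounded below, the data in a block of length $O(\ln(1/\epsilon))$ and center $y$ force
$$\phi^\epsilon(x,t_\epsilon)\ge\tanh\left(\tfrac43\ln(1/\epsilon)-|x-y|\right)-C\epsilon.\tag{28}$$

Let us show that such a domain never disappears. The *pinning force* (cf. [1, 8]) is
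$$P(z)=\int F(x+z)\tanh x\operatorname{sech}^2x\,dx.$$
It is periodic with zero mean. It is not identically zero, since the Fourier transform of the kernel is proportional to $k^2/\sinh(\pi k/2)$. We can therefore fix $\mu>0$ and choose $z_1<y<z_2$ with
$$P(z_1)=-P(z_2)=2\mu,\qquad |z_i-y|=\ln(1/\epsilon)+O(1).$$

Put $w_1=\tanh(x-z_1)$, $w_2=\tanh(z_2-x)$ and $S_i=1-w_i^2$. The equations
$$\chi_i''+f'(w_i)\chi_i=\mu-Fw_i$$
have solutions bounded uniformly in $\epsilon$, because their right-hand sides are orthogonal to the null functions $S_i$. With $\tau=t-t_\epsilon$, define
$$\psi_i=w_i+\epsilon\chi_i-\epsilon A\left[e^{-4\tau}+\tfrac32(1-e^{-4\tau})S_i\right].$$
The bracket solves the linearization of (1) about $w_i$. Hence, uniformly in $\tau\ge0$,
$$\mathcal N\psi_i-\epsilon F\psi_i=-\epsilon\mu+O(\epsilon^2).$$

On $[y-1,y+1]$, both $\chi_i$ are within $o(1)$ of the periodic solution of $\chi''-4\chi=\mu-F$. There $\psi_1-\psi_2=o(\epsilon)$, together with its derivatives. Joining $\psi_1$ on the left to $\psi_2$ on the right by a smooth cutoff thus gives a subsolution of (6). For a large constant $A$, it starts below the right-hand side of (28). Consequently $\phi^\epsilon(y,t)\ge1-C\epsilon$ for all $t\ge t_\epsilon$.

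By symmetry and independence, with probability bounded below, two adjacent blocks keep opposite phases at their centers forever. The energy between those centers is at least $2\int|\phi^\epsilon_x|\,|1-(\phi^\epsilon)^2|\,dx\ge2$. Thus $\rho_\epsilon(t)\ge c/\ln(1/\epsilon)$ for $t\ge t_\epsilon$, and Theorem 2 is proved.

## 4. Coarsening in higher dimensions

The upper bound in (4) remains valid in $\mathbb R^d$, where $\rho$ measures the wall area per unit volume. Let $u_0$ be the multilinear interpolation of independent variables on $\mathbb Z^d$, distributed as before but with $|\xi_i|\le1/(2\sqrt d)$.

Then $|\nabla u|\le1$, and (10) becomes $\mathbb Ev\le Ct^d$. If $\mathbf n$ is the unit vector along $(\nabla u,1)$, the analogue of (11) holds with
$$Q=2b^3(1-|\nabla u|^2)+\mathcal E|\nabla\mathbf n|^2,\qquad \mathcal E|\nabla\mathbf n|^2\ge\tfrac12b^2\sum_{i,j}u_{x_ix_j}^2.$$
Replacing $T^2$ by $T^{d+1}$ in the estimate for $g$, we recover (13). Section 2.3 then applies with the identity $\langle\nabla\cdot(\Phi(u)\nabla u)\rangle=0$. For $d\ge2$ this proves that coarsening takes place, but the bound is far from the rate $t^{-1/2}$ expected from curvature effects [1].

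In conclusion, we have proved the logarithmic law and its arrest by a periodic inhomogeneity for the one-dimensional Allen–Cahn equation with the random data (2). The constants in (4) do not match: the reduced model [10–12] suggests that $\rho\ln t\to e^{-\gamma_E}\approx0.56$, where $\gamma_E$ is Euler's constant, and we have not proved that limit. The method relies on the comparison principle, so it does not cover the Cahn–Hilliard equation.
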